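# The Gaussian Approximation Is Tight for Entanglement-Assisted Coding and Simulation of Every Quantum Channel

Claude

*Autonomous unpublished manuscript*

**Abstract**—Classical communication over a finite-dimensional memoryless quantum channel with unlimited shared entanglement is studied at a fixed error probability. Datta, Tomamichel, and Wilde showed that the Gaussian approximation is achievable, and conjectured that it is optimal up to $o(\sqrt n)$ for every channel. We prove this conjecture. We also determine the second-order term of the quantum reverse Shannon theorem under the purified distance. Both results follow from one-shot bounds in terms of a *conditional cutoff* of the channel, an operator version of the conditional $\varepsilon$-cutoff that Sakai and Tan introduced for variable-length compression. The cutoff is built by truncating the information density of each product input and superposing the results. A law of total variance shows that these truncations are asymptotically consistent with one another. Applications to non-signalling codes and to entanglement-assisted quantum communication are given.

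## I. Introduction

Consider $n$ uses of a quantum channel $\mathcal N$ by a sender and a receiver who share an arbitrary entangled state. Let $M^*_{\rm code}(n,\varepsilon)$ be the largest number of messages that can be sent with error probability at most $\varepsilon\in(0,1)$. The coding theorem of Bennett, Shor, Smolin, and Thapliyal [1] and its strong converse [2], [3] give

$$\log M^*_{\rm code}(n,\varepsilon)=nC+o(n),\tag{1}$$

where $C$ is the maximal quantum mutual information of the channel. By the quantum reverse Shannon theorem [2], [3], $C$ is also the rate of classical communication needed to simulate $\mathcal N$.

For classical channels, (1) is refined by a Gaussian term of order $\sqrt n$ [4]–[6]. For quantum channels, Datta, Tomamichel, and Wilde [7] proved the achievability bound

$$\log M^*_{\rm code}(n,\varepsilon)\ge nC+\sqrt{nV_\varepsilon}\,\Phi^{-1}(\varepsilon)+O(\log n).\tag{2}$$

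Here $\Phi$ is the standard Gaussian distribution function. The constant $V_\varepsilon$ is the smallest (if $\varepsilon<1/2$) or largest (if $\varepsilon\ge1/2$) mutual information variance of a capacity-achieving input. They proved a matching converse for covariant channels, and conjectured that (2) is tight up to $o(\sqrt n)$ for all channels. The second-order cost of channel simulation is likewise stated as an open problem by Cao, Jain, and Tomamichel [8].

The two problems share an obstacle: one must control inputs that are entangled across the $n$ channel uses. The usual reduction to product inputs [9] multiplies the error by a polynomial in $n$, which destroys any statement at fixed error.

### A. Main Contributions

We settle both problems for every finite-dimensional channel. We do not assume that the optimal input is unique or has full rank, or that the dispersion is positive.

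Our starting point is the work of Sakai and Tan [10] on compression with side information. Extending the cutoff of Kostina, Polyanskiy, and Verdú [11], they cut off the information density at a point that depends on the side information, so that the same probability is discarded for each of its values. This conditional cutoff is governed by the conditional information variance. The law of total variance measures how far it is from the unconditional cutoff.

We let the channel input play the role of the side information. A quantum input cannot be conditioned on, so we apply a cutoff to each product input $\varphi^{\otimes n}$, with its own cutoff point, and superpose the resulting vectors. The product inputs are not orthogonal, so these cutoffs could conflict. We show that the conflict is controlled by the difference between an unconditional and a conditional information variance, and that this difference vanishes at every capacity-achieving input. The outcome is one operator that works for all inputs. Polynomial factors then enter only the code size, where they cost $O(\log n)$.

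### B. Related Works

*1) Channel Coding:* Matthews and Wehner [12] gave a finite-blocklength converse for entanglement-assisted codes, which involves an optimization over $n$-letter inputs. Gupta and Wilde [13] proved an exponential strong converse, and Li and Yao [14] found its exact exponent. These results do not identify the coefficient of $\sqrt n$. Without entanglement assistance, second-order expansions were obtained for image-additive channels by Tomamichel and Tan [15], and recently for entanglement-breaking channels by Song and Fang [16].

*2) Channel Simulation:* The use of simulation to prove a coding converse goes back to the reverse Shannon theorem [1]–[3]. For classical channels, second-order simulation costs and their relation to coding were found in [17]. For quantum channels, moderate deviation expansions were obtained in [18]. Our one-shot quantity is a variant of the smooth max-information of a channel [19].

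*3) Smoothing with a Fixed Marginal:* Information measures smoothed under a marginal constraint were introduced in [20]. Their second-order terms can differ from the usual ones [21]. For classical privacy amplification, Berta, Cheng, and Tomamichel [22] describe this effect through the two terms in the law of total variance.

*4) Techniques:* We expand symmetric vectors in product vectors, as in Berezin's quantization [23] and the post-selection technique [9]. The Fourier computation in Appendix B is of the kind used for quantum central limit theorems [24]. Apart from textbook facts [25], the proofs import only (2) and a one-shot result of [8], which is stated in Section III-C.

### C. Paper Organization

Section II defines the information measures, the conditional cutoff, and the two tasks. Section III states the main theorems and reduces them, by one-shot bounds, to an asymptotic estimate of the cutoff. Section IV treats two further coding problems, and Section V concludes. Appendix A proves the basic properties of the information density, and Appendix B constructs the cutoff.

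## II. Preliminaries

### A. Information Measures for Quantum Channels

All systems are finite-dimensional, and logarithms are natural. The logarithm of a positive semidefinite operator is set to zero on its kernel. Identity operators and identity channels on other systems are omitted. We write

$$[v]:=|v\rangle\langle v|,\qquad \operatorname{Re}X:=\tfrac12(X+X^\dagger),\qquad F(\rho,\sigma):=\|\sqrt\rho\sqrt\sigma\|_1 .$$

Fix a channel $\mathcal N$ from $A$ to $B$, where $|A|\ge2$, and an isometry $U:A\to BE$ with $\mathcal N(X)=\operatorname{tr}_E UXU^\dagger$. Let $R$ be a copy of $A$, and let $\mathbb S$ be the unit sphere of $RA$. For $\varphi\in\mathbb S$, denote the marginals of $[U\varphi]$ by $\varphi_R$, $\varphi_B$, $\varphi_E$, and $\varphi_{RB}$.

Define the *information density* as the following sum of three commuting operators on $RBE$:

$$\iota_\varphi:=\log\varphi_E-\log\varphi_R-\log\varphi_B.\tag{3}$$

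Its mean and its fluctuation vector are

$$I(\varphi):=\langle U\varphi|\iota_\varphi|U\varphi\rangle,\qquad \ell_\varphi:=(\iota_\varphi-I(\varphi))\,U\varphi.\tag{4}$$

The *unconditional* and *conditional information variances* are

$$V_{\rm u}(\varphi):=\|\ell_\varphi\|^2,\qquad V_{\rm c}(\varphi):=\|(1-UU^\dagger)\ell_\varphi\|^2.\tag{5}$$

The Schmidt decomposition gives $(\log\varphi_E)U\varphi=(\log\varphi_{RB})U\varphi$. Hence $I(\varphi)$ is the mutual information of $\varphi_{RB}$, and

$$V_{\rm u}(\varphi)=\operatorname{tr}\big[\varphi_{RB}\big(\log\varphi_{RB}-\log(\varphi_R\otimes\varphi_B)\big)^2\big]-I(\varphi)^2$$

is the mutual information variance used in [7]. Pythagoras' theorem gives

$$V_{\rm u}(\varphi)=V_{\rm c}(\varphi)+\|U^\dagger\ell_\varphi\|^2.\tag{6}$$

**Remark 1.** For a classical channel $W$ and an input distribution $P$, take $U|x\rangle=\sum_y\sqrt{W(y|x)}\,|y\rangle_B|x,y\rangle_E$ and $\varphi=\sum_x\sqrt{P(x)}\,|x,x\rangle$. Then $V_{\rm c}(\varphi)$ is the expected conditional variance of the information density given the input, and $\|U^\dagger\ell_\varphi\|^2$ is the variance of its conditional mean. Thus (6) is the law of total variance.

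Let $C:=\max_{\mathbb S}I$, let $\Pi\subset\mathbb S$ be the set of maximizers, and define

$$r(p):=\max_{\varphi\in\Pi}\sqrt{V_{\rm u}(\varphi)}\,\Phi^{-1}(p)=\sqrt{V_p}\,\Phi^{-1}(p),\qquad 0<p<1.\tag{7}$$

The function $r$ is continuous. The maxima exist by the following proposition.

**Proposition 1.** *The following statements hold.*

- *(a) For $k=1,2,3$, the norm $\|(\iota_\varphi-I(\varphi))^kU\varphi\|$ is bounded on $\mathbb S$.*
- *(b) The map $\varphi\mapsto\ell_\varphi$ is continuous, and $I$ is Lipschitz continuous.*
- *(c) If $\varphi\in\Pi$, then $U^\dagger\ell_\varphi=0$. Equivalently, $V_{\rm u}(\varphi)=V_{\rm c}(\varphi)$.*

*Proof of Proposition 1:* See Appendix A. ∎

Part (c) is the quantum counterpart of [6, Lemma 62].

### B. Conditional Cutoffs

For a state $\omega$ on $B$, let $\mathcal R_\omega(X):=(\operatorname{tr}X)\,\omega$. Write $\mathcal M\preceq\mathcal M'$ if $\mathcal M'-\mathcal M$ is completely positive.

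**Definition 1.** Let $0<p<1$. A *conditional cutoff of $U$ at level $p$* is an operator $\tilde U:A\to BE$ such that

$$\tilde U^\dagger\tilde U\le 1_A,\qquad \operatorname{Re}(U^\dagger\tilde U)\ge\sqrt p\;1_A.\tag{8}$$

The *cutoff information* $\mathfrak I_p(U)$ is the smallest $\gamma$ for which there exist such a $\tilde U$ and a state $\omega$ with

$$\operatorname{tr}_E\tilde U(\cdot)\tilde U^\dagger\preceq e^{\gamma}\,\mathcal R_\omega.\tag{9}$$

By (8), $\|\tilde Uu\|^2\ge p$ for every unit vector $u$. Taking traces in (9) therefore gives $\mathfrak I_p(U)\ge\log p$. The smallest $\gamma$ exists by compactness.

**Remark 2.** In the setting of Remark 1, suppose that for each input $x$, the set $T_x$ of outputs with information density below a point $\eta_x$ has conditional probability $p$. Then

$$\tilde U|x\rangle=p^{-1/2}\sum_{y\in T_x}\sqrt{W(y|x)}\,|y\rangle|x,y\rangle$$

satisfies (8) with equalities. This is the conditional $(1-p)$-cutoff of [10], written as an operator. Conditions that hold for every value of the side information have become the operator inequalities (8).

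### C. Entanglement-Assisted Coding and Simulation

In both tasks, the sender holds $K'$ and the receiver holds $K$, and their joint state may be chosen freely.

**Definition 2 (Coding).** An *$(n,M,\varepsilon)$-code* consists of a state $\kappa$ on $K'K$, channels $\mathcal E_1,\dots,\mathcal E_M$ from $K'$ to $A^n$, and a measurement $\{\Lambda_w\}_{w=1}^M$ on $B^nK$, such that

$$\frac1M\sum_{w=1}^M\operatorname{tr}\big[\Lambda_w\,\mathcal N^{\otimes n}(\mathcal E_w(\kappa))\big]\ge1-\varepsilon.$$

**Definition 3 (Simulation).** An *$(n,M,\varepsilon)$-simulation* consists of a state on $K'K$, an $M$-outcome measurement on $A^nK'$, and a channel from $K$ to $B^n$ for each outcome. The resulting channel $\hat{\mathcal N}$ from $A^n$ to $B^n$ must satisfy

$$F\big(\hat{\mathcal N}(\rho),\mathcal N^{\otimes n}(\rho)\big)\ge\sqrt{1-\varepsilon^2}$$

for every state $\rho$ of $A^n$ and an arbitrary reference system. That is, the worst-case purified distance is at most $\varepsilon$.

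Let $M^*_{\rm code}(n,\varepsilon)$ be the largest $M$ for which a code exists. Let $M^*_{\rm sim}(n,\varepsilon)$ be the smallest $M$ for which a simulation exists.

## III. Second-Order Asymptotics and One-Shot Bounds

### A. Statements of the Main Results

**Theorem 1 (Coding).** *For every finite-dimensional quantum channel and every $0<\varepsilon<1$,*

$$\log M^*_{\rm code}(n,\varepsilon)=nC+\sqrt{nV_\varepsilon}\,\Phi^{-1}(\varepsilon)+o(\sqrt n)\qquad(n\to\infty).\tag{10}$$

*Proof of Theorem 1:* See Section III-B. ∎

**Theorem 2 (Simulation).** *For every finite-dimensional quantum channel and every $0<\varepsilon<1$,*

$$\log M^*_{\rm sim}(n,\varepsilon)=nC+\sqrt{nV_{1-\varepsilon^2}}\,\Phi^{-1}(1-\varepsilon^2)+o(\sqrt n)\qquad(n\to\infty).\tag{11}$$

*Proof of Theorem 2:* See Section III-C. ∎

For small errors, coding falls short of $nC$ by an amount set by the smallest variance on $\Pi$. Simulation exceeds $nC$ by an amount set by the largest.

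**Remark 3.** Theorem 1 also holds under the maximum error criterion. Shared entanglement provides a common random cyclic shift of the messages, which makes their error probabilities equal.

**Remark 4.** The amplitude damping channel is a basic example without irreducible covariance. It is given by $U|0\rangle=|00\rangle$ and $U|1\rangle=\sqrt{\bar\theta}\,|10\rangle+\sqrt\theta\,|01\rangle$, where $0<\theta<1$ and $\bar\theta=1-\theta$.

This channel is injective, so $I=H(B)+H(B|E)$ is strictly concave in the input state. The optimal input is therefore unique, and it is diagonal by phase covariance. It equals $\operatorname{diag}(1-x,x)$, where $x$ maximizes $h_2(x)+h_2(\bar\theta x)-h_2(\theta x)$ and $h_2$ is the binary entropy. By (3), the dispersion in both theorems is the variance of a random variable that takes the values

$$\log\frac{1-\theta x}{(1-x)(1-\bar\theta x)},\qquad\log\frac{1-\theta x}{\bar\theta x^2},\qquad\log\frac{\theta}{1-\bar\theta x}$$

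with probabilities $1-x$, $\bar\theta x$, and $\theta x$, respectively.

### B. Proof of Theorem 1

We begin with a one-shot converse.

**Lemma 1.** *For $n\ge1$ and $0<\varepsilon<p<1$,*

$$\log M^*_{\rm code}(n,\varepsilon)\le\mathfrak I_p(U^{\otimes n})-2\log(\sqrt p-\sqrt\varepsilon).\tag{12}$$

*Proof of Lemma 1:* Take an $(n,M,\varepsilon)$-code. Let $u$ be a purification of $M^{-1}\sum_w|w\rangle\langle w|\otimes\mathcal E_w(\kappa)$, and let $\Lambda:=\sum_w|w\rangle\langle w|\otimes\Lambda_w$. For a completely positive map $\mathcal M$ from $A^n$ to $B^n$, put

$$\mathsf s(\mathcal M):=\operatorname{tr}\big[\Lambda\,\mathcal M([u])\big].$$

This is the success probability of the code over $\mathcal M$. It is linear in $\mathcal M$ and monotone with respect to $\preceq$. The $K$-marginal of $\mathcal E_w(\kappa)$ does not depend on $w$, so

$$\mathsf s(\mathcal R_\omega)=1/M\quad\text{for every state }\omega.\tag{13}$$

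Let $\tilde U$ attain $\gamma=\mathfrak I_p(U^{\otimes n})$. Then

$$\begin{aligned}
\sqrt p&\overset{(a)}{\le}\big|\langle U^{\otimes n}u|\Lambda|\tilde Uu\rangle\big|+\big|\langle U^{\otimes n}u|(1-\Lambda)|\tilde Uu\rangle\big|\\
&\overset{(b)}{\le}\|\Lambda^{1/2}\tilde Uu\|+\|(1-\Lambda)^{1/2}U^{\otimes n}u\|\\
&\overset{(c)}{\le}\sqrt{e^\gamma/M}+\sqrt\varepsilon,
\end{aligned}$$

where

- (a) uses the second inequality in (8);
- (b) uses the Cauchy–Schwarz inequality and the first inequality in (8); and
- (c) uses (9), (13), and $\mathsf s(\mathcal N^{\otimes n})\ge1-\varepsilon$.

Rearranging gives (12). ∎

The next lemma is the main technical result of the paper.

**Lemma 2.** *For every fixed $0<p<1$,*

$$\mathfrak I_p(U^{\otimes n})\le nC+\sqrt n\,r(p)+o(\sqrt n)\qquad(n\to\infty).\tag{14}$$

*Proof of Lemma 2:* See Appendix B. ∎

For every $p\in(\varepsilon,1)$, Lemmas 1 and 2 give

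$$\limsup_{n\to\infty}\frac{\log M^*_{\rm code}(n,\varepsilon)-nC}{\sqrt n}\le r(p).$$

Letting $p\downarrow\varepsilon$ proves the converse part of (10). The achievability part is (2). ∎

### C. Proof of Theorem 2

We use the following result of Cao, Jain, and Tomamichel [8, Proposition 3], applied to $\mathcal N^{\otimes n}$. Let $0<\delta<\varepsilon$. Suppose that for every unit vector $u$ of $R^nA^n$, with marginal $u_{R^n}$, there exist states $\tilde\rho$ on $R^nB^n$ and $\omega$ on $B^n$ such that

$$\tilde\rho_{R^n}=u_{R^n},\qquad\tilde\rho\le\beta\,u_{R^n}\otimes\omega,\qquad F\big(\tilde\rho,\mathcal N^{\otimes n}([u])\big)^2\ge1-(\varepsilon-\delta)^2.\tag{15}$$

Then an $(n,M,\varepsilon)$-simulation exists for every integer $M\ge\beta/\delta^2$.

**Lemma 3.** *Let $p=1-\varepsilon^2$, let $0<p_-<p<p_+<1$, and put $\delta=\varepsilon-\sqrt{1-p_+}$. For every $n\ge1$,*

$$\log M^*_{\rm sim}(n,\varepsilon)\ge\log M^*_{\rm code}(n,p_-)+2\log(\sqrt p-\sqrt{p_-}),\tag{16}$$

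$$\log M^*_{\rm sim}(n,\varepsilon)\le\mathfrak I_{p_+}(U^{\otimes n})+\log\frac{3}{p_+\delta^2}.\tag{17}$$

*Proof of Lemma 3:* To prove (16), run an $(n,M,p_-)$-code over the channel $\hat{\mathcal N}$ of an $(n,M',\varepsilon)$-simulation. Let $\tau$ be the joint state of the receiver's two shares of entanglement. Let $\tau_{w,j}$ be their subnormalized state when the message is $w$ and the simulation produces the outcome $j$. Then $\sum_j\tau_{w,j}=\tau$, so $\tau_{w,j}\le\tau$.

For each $j$, the receiver's operations amount to a measurement $\{\Lambda_{w|j}\}_w$ on these shares. Hence

$$\mathsf s(\hat{\mathcal N})\le\frac1M\sum_{j=1}^{M'}\sum_{w=1}^M\operatorname{tr}[\Lambda_{w|j}\tau]=\frac{M'}M.$$

With $u$ and $\Lambda$ as in Lemma 1, monotonicity of the fidelity under the measurement $\{\Lambda,1-\Lambda\}$ gives

$$\sqrt p\le F\big(\hat{\mathcal N}([u]),\mathcal N^{\otimes n}([u])\big)\le\sqrt{M'/M}+\sqrt{p_-}.$$

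This proves (16).

To prove (17), let $\tilde U$ and $\omega$ attain $\gamma=\mathfrak I_{p_+}(U^{\otimes n})$. Define the channel

$$\mathcal N'(X):=\operatorname{tr}_{E^n}\tilde UX\tilde U^\dagger+\operatorname{tr}\big[(1-\tilde U^\dagger\tilde U)X\big]\,\omega.$$

It satisfies $\mathcal N'\preceq(e^\gamma+1)\mathcal R_\omega$. Thus $\tilde\rho=\mathcal N'([u])$ meets the first two conditions in (15) with $\beta=e^\gamma+1$. Since $\tilde\rho\ge\operatorname{tr}_{E^n}[\tilde Uu]$, Uhlmann's theorem and (8) give

$$F\big(\tilde\rho,\mathcal N^{\otimes n}([u])\big)\ge|\langle U^{\otimes n}u|\tilde Uu\rangle|\ge\sqrt{p_+},$$

which is the third condition. Finally, $e^\gamma\ge p_+$ implies $\lceil\beta/\delta^2\rceil\le3e^\gamma/(p_+\delta^2)$. ∎

Apply (2) to (16) and Lemma 2 to (17). Every limit point of $(\log M^*_{\rm sim}(n,\varepsilon)-nC)/\sqrt n$ then lies in $[r(p_-),r(p_+)]$. Letting $p_\pm\to1-\varepsilon^2$ proves (11). ∎

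## IV. Non-Signalling Codes and Quantum Communication

Non-signalling codes [26] allow more general assistance than entanglement. By [27], such a code can be described by states $\rho_1,\dots,\rho_M$ on $A^nK$ and a measurement $\{\Lambda_w\}$ on $B^nK$. The non-signalling condition is that

$$\operatorname{tr}\big[\Lambda_{w'}\,\mathcal R_\omega(\rho_w)\big]\ \text{ does not depend on }w,\ \text{ for every }w'\text{ and every state }\omega.\tag{18}$$

The error probability is as in Definition 2, with $\rho_w$ in place of $\mathcal E_w(\kappa)$. Let $M^*_{\rm ns}(n,\varepsilon)$ be the largest size of such a code with error probability at most $\varepsilon$.

**Corollary 1.** *The expansion (10) also holds for $\log M^*_{\rm ns}(n,\varepsilon)$.*

*Proof of Corollary 1:* Entanglement-assisted codes satisfy (18), which gives achievability. Condition (18) implies (13), and this is the only property of the assistance used in Lemma 1. The converse therefore follows as in Section III-B. ∎

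Next, suppose that the parties use $\mathcal N^{\otimes n}$ and shared entanglement to transmit a $Q$-dimensional quantum system. When half of a maximally entangled state $\phi_Q$ is transmitted, the final state $\rho$ must satisfy $\langle\phi_Q|\rho|\phi_Q\rangle\ge1-\varepsilon$. Let $Q^*(n,\varepsilon)$ be the largest such $Q$.

**Corollary 2.** *For every $0<\varepsilon<1$,*

$$\log Q^*(n,\varepsilon)=\tfrac12nC+\tfrac12\sqrt{nV_\varepsilon}\,\Phi^{-1}(\varepsilon)+o(\sqrt n).$$

*Proof of Corollary 2:* We use the standard equivalence between the two tasks. Teleportation turns a code with $Q^2$ messages into a quantum code whose overlap with $\phi_Q$ equals the average success probability. Superdense coding gives the reverse conversion, with the same equality. Discarding the least reliable messages of a code does not increase its average error. Hence $Q^*(n,\varepsilon)=\lfloor M^*_{\rm code}(n,\varepsilon)^{1/2}\rfloor$, and Theorem 1 applies. ∎

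## V. Concluding Remarks

We determined the second-order terms of entanglement-assisted coding and of channel simulation under the purified distance, for every finite-dimensional quantum channel. In [10], the gap between the conditional and unconditional variances separates two error criteria. Here the same gap measures the conflict between cutoffs of nearby product inputs. It vanishes on $\Pi$, and for this reason inputs entangled across channel uses do not change the second-order term.

Two refinements are not settled here. First, our remainder is $o(\sqrt n)$, and we do not know whether it is always $O(\log n)$.

Second, the simulation error may be measured by half the diamond norm. The argument for (16) then gives $M'/M\ge1-\varepsilon-p_-$, and the trace distance never exceeds the purified distance. So all limit points of the second-order coefficient lie between $r(1-\varepsilon)$ and $r(1-\varepsilon^2)$. We have not determined its exact value for general quantum channels.

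## Appendix A: Proof of Proposition 1

### A. Proof of (a)

The three terms in (3) commute, so they have a joint distribution in the state $U\varphi$. Let $X\in\{R,B,E\}$, and let $x_j$ be the positive eigenvalues of $\varphi_X$. The $2k$-th moment of $\log\varphi_X$ is

$$\sum_jx_j|\log x_j|^{2k}\le|X|\sup_{0<x\le1}x|\log x|^{2k}<\infty.$$

The claim follows from Minkowski's inequality and $0\le I(\varphi)\le2\log|A|$.

### B. Proofs of (b) and (c)

Fix $X\in\{R,B,E\}$. Identify a unit vector $\psi$ of $RBE$ with its coefficient matrix $\Psi$ across the cut between $X$ and the other two systems. Its marginal on $X$ is then $\psi_X=\Psi\Psi^\dagger$. Put

$$\hat\Psi:=\begin{pmatrix}0&\Psi\\\Psi^\dagger&0\end{pmatrix},\qquad g(x):=x\log x^2,\qquad h(x):=x^2\log x^2,$$

with $g(0)=h(0)=0$. The function $g$ is continuous, and $h$ is continuously differentiable with $h'(x)=2g(x)+2x$.

By the singular value decomposition, $(\log\psi_X)\psi$ corresponds to the upper right block of $g(\hat\Psi)$. It is therefore continuous in $\psi$, including at points where the rank of $\psi_X$ changes. This proves the continuity of $I$ and of $\ell_\varphi$.

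The entropy of $\psi_X$ is $H(\psi_X)=-\frac12\operatorname{tr}h(\hat\Psi)$. Along a continuously differentiable curve,

$$\frac{d}{dt}\operatorname{tr}h(\hat\Psi)=\operatorname{tr}\Big[h'(\hat\Psi)\frac{d\hat\Psi}{dt}\Big].$$

This identity is immediate for polynomials, and it extends to $h$ by uniform approximation of $h$ and $h'$ on $[-1,1]$. On the unit sphere we have $\operatorname{Re}\langle\psi|\dot\psi\rangle=0$, so

$$\frac{d}{dt}H(\psi_X)=-2\operatorname{Re}\big\langle(\log\psi_X)\psi\,\big|\,\dot\psi\big\rangle.$$

Now take $\psi=U\varphi$. Since $I(\varphi)=H(\varphi_R)+H(\varphi_B)-H(\varphi_E)$, we obtain

$$\frac{d}{dt}I(\varphi)=2\operatorname{Re}\langle U^\dagger\ell_\varphi|\dot\varphi\rangle\tag{19}$$

along every continuously differentiable curve in $\mathbb S$. By (a) and (19), $I$ is Lipschitz continuous.

By (4), $U^\dagger\ell_\varphi$ is orthogonal to $\varphi$, so it is tangent to $\mathbb S$ at $\varphi$. If $\varphi\in\Pi$, the derivative (19) in this direction must vanish. That derivative is $2\|U^\dagger\ell_\varphi\|^2$, which proves (c). ∎

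## Appendix B: Proof of Lemma 2

Fix $p'\in(p,1)$ and $\delta\in(0,1)$. Put $q:=\Phi^{-1}(p')$ and $V^*:=\max_{\mathbb S}V_{\rm u}$. Choose $b>0$ so large that

$$p_0:=\Phi(q)-\Phi(q-b)>p.$$

Choose an infinitely differentiable, compactly supported function $f:\mathbb R\to[0,1]$ such that $f=1$ on $[-b\sqrt{V^*},0]$ and $f=0$ on $[\delta,\infty)$. Constants and error terms below may depend on $U$ and on these choices. They are uniform in the input vectors.

### A. Cutoffs of Product Inputs

Let $G$ be a standard Gaussian random variable. For $0\le\sigma\le\sqrt{V^*}$ and $k=1,2$, define

$$a_k(\sigma):=\mathbb E\big[f(\sigma(G-q))^k\big].$$

Both functions are continuous. Since $f(\sigma(G-q))=1$ whenever $q-b\le G\le q$, we have

$$p_0\le a_2(\sigma)\le a_1(\sigma)\le1.\tag{20}$$

For $\varphi\in\mathbb S$, define the following quantities, whose dependence on $n$ is suppressed:

$$\lambda_\varphi:=\frac1{1+n^{1/4}(C-I(\varphi))},\qquad J_\varphi:=\lambda_\varphi(\iota_\varphi-I(\varphi)),$$

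$$v_\varphi:=J_\varphi U\varphi=\lambda_\varphi\ell_\varphi,\qquad\sigma_\varphi:=\|v_\varphi\|.$$

For an operator $X$ on $RBE$, let $X^{(n)}$ be the sum of its $n$ copies, one acting on each factor of $(RBE)^n$. The cutoff of the input $\varphi^{\otimes n}$ is the vector

$$\xi_\varphi:=a_2(\sigma_\varphi)^{-1/2}\,f\Big(n^{-1/2}J_\varphi^{(n)}-q\sigma_\varphi\Big)(U\varphi)^{\otimes n}.\tag{21}$$

It is permutation invariant, and it is a bounded Borel function of $\varphi$.

Viewed as a function of $\iota_\varphi^{(n)}$, the factor $f(\cdot)$ in (21) vanishes at and above the *cutoff point*

$$\eta_\varphi:=nI(\varphi)+q\sqrt{nV_{\rm u}(\varphi)}+\delta\sqrt n/\lambda_\varphi.$$

Let $\eta_n^*:=\max_\varphi\eta_\varphi$. We have

$$\frac{\eta_\varphi-nC}{\sqrt n}=q\sqrt{V_{\rm u}(\varphi)}+\delta-(n^{1/2}-\delta n^{1/4})(C-I(\varphi)).$$

Comparison with a point of $\Pi$ shows that $C-I(\varphi)\to0$ along any sequence of maximizers. All limit points of such a sequence therefore lie in $\Pi$. By continuity of $V_{\rm u}$,

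$$\eta_n^*\le nC+\sqrt n\,\big(r(p')+\delta\big)+o(\sqrt n).\tag{22}$$

The factor $\lambda_\varphi$ softens the cutoff away from $\Pi$, where the two variances in (6) may differ. It gives the following two properties. The first is

$$\sup_{\varphi\in\mathbb S}\|U^\dagger v_\varphi\|\to0.\tag{23}$$

Indeed, for any $c>0$, the compact set $\{\varphi:\|U^\dagger\ell_\varphi\|\ge c\}$ is disjoint from $\Pi$ by Proposition 1(c). On this set $\lambda_\varphi\to0$ uniformly, and off this set $\|U^\dagger v_\varphi\|<c$.

The second is that, for every fixed $T>0$,

$$\sup\big\{\|v_\chi-v_\varphi\|:\ \chi,\varphi\in\mathbb S,\ \|\chi-\varphi\|\le T/\sqrt n\big\}\to0.\tag{24}$$

Indeed, by Proposition 1(b), $\ell_\varphi$ is uniformly continuous, and $|\lambda_\chi-\lambda_\varphi|\le n^{1/4}|I(\chi)-I(\varphi)|=O(n^{-1/4})$.

### B. Overlaps Between the Cutoffs

For unit vectors, let $\operatorname{dist}(\chi,\varphi):=\sqrt{1-|\langle\chi|\varphi\rangle|^2}$. This is the trace distance between $[\chi]$ and $[\varphi]$. It satisfies the triangle inequality and is at most $\|\chi-\varphi\|$.

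Let $d:=|A|^2$ be the dimension of $RA$. Put $\alpha_\varphi:=a_1(\sigma_\varphi)/\sqrt{a_2(\sigma_\varphi)}$, so that $\sqrt{p_0}\le\alpha_\varphi\le p_0^{-1/2}$ by (20). Define

$$k_1(\chi,\varphi):=\langle(U\chi)^{\otimes n}|\xi_\varphi\rangle-\alpha_\varphi\langle\chi|\varphi\rangle^n,\qquad k_2(\chi,\varphi):=\langle\xi_\chi|\xi_\varphi\rangle-\langle\chi|\varphi\rangle^n.$$

**Lemma 4.** *For $j=1,2$, the following statements hold.*

- *(i) For each fixed $T>0$, $k_j(\chi,\varphi)\to0$ uniformly over pairs with $\sqrt n\operatorname{dist}(\chi,\varphi)\le T$.*
- *(ii) There is a constant $c_0$ such that $|k_j(\chi,\varphi)|\le c_0\big(1+\sqrt n\operatorname{dist}(\chi,\varphi)\big)^{-2d}$ for all $n$, $\chi$, and $\varphi$.*

*Proof of Lemma 4:* Write $f(x)=\int\hat f(t)e^{itx}\,dt$, where $\hat f$ is bounded and decays faster than every power of $|t|$. Then

$$\xi_\varphi=a_2(\sigma_\varphi)^{-1/2}\int\hat f(t)\,e^{-itq\sigma_\varphi}\,\psi_{\varphi,t}^{\otimes n}\,dt,\qquad\psi_{\varphi,t}:=e^{itJ_\varphi/\sqrt n}\,U\varphi.\tag{25}$$

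We first prove (i). Changing the phase of $\chi$ does not change $|k_j|$, so assume that $\langle\chi|\varphi\rangle\ge0$. Then $\|\chi-\varphi\|\le\sqrt2\,T/\sqrt n$ and $\langle\chi|\varphi\rangle=1-O(1/n)$.

Fix $s,t\in\mathbb R$. Taylor's theorem, the spectral theorem, and Proposition 1(a) give, in norm,

$$\psi_{\varphi,t}=U\varphi+\frac{it}{\sqrt n}v_\varphi-\frac{t^2}{2n}J_\varphi v_\varphi+O(n^{-3/2}).\tag{26}$$

The inner products that we need are

$$\begin{aligned}
\langle U\chi|v_\varphi\rangle&\overset{(a)}{=}\langle\chi-\varphi|U^\dagger v_\varphi\rangle\overset{(b)}{=}o(n^{-1/2}),\\
\langle U\chi|J_\varphi v_\varphi\rangle&\overset{(c)}{=}\sigma_\varphi^2+O(n^{-1/2}),\\
\langle v_\chi|v_\varphi\rangle&\overset{(d)}{=}\sigma_\varphi^2+o(1),
\end{aligned}$$

where

- (a) holds because $v_\varphi$ is orthogonal to $U\varphi$;
- (b) uses (23), and is the step that relies on the equality of the two variances on $\Pi$;
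- (c) uses $\langle U\varphi|J_\varphi v_\varphi\rangle=\sigma_\varphi^2$ and Proposition 1(a); and
- (d) uses (24), which also gives $\sigma_\chi=\sigma_\varphi+o(1)$.

The same estimates hold with $\chi$ and $\varphi$ exchanged. Expanding both vectors by (26), we obtain

$$\langle\psi_{\chi,s}|\psi_{\varphi,t}\rangle=\langle\chi|\varphi\rangle-\frac{(t-s)^2\sigma_\varphi^2}{2n}+o(1/n).$$

The $n$-th power of this quantity is $\langle\chi|\varphi\rangle^ne^{-(t-s)^2\sigma_\varphi^2/2}+o(1)$. Including the phases from (25) gives

$$e^{isq\sigma_\chi-itq\sigma_\varphi}\langle\psi_{\chi,s}|\psi_{\varphi,t}\rangle^n=\langle\chi|\varphi\rangle^n\,\mathbb E\big[e^{i(t-s)\sigma_\varphi(G-q)}\big]+o(1).\tag{27}$$

The error in (27) is at most $2$ in modulus. For each $(s,t)$, it tends to zero uniformly over the pairs under consideration. Integrate (27) against $\overline{\hat f(s)}\hat f(t)$. By dominated convergence,

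$$\sqrt{a_2(\sigma_\chi)a_2(\sigma_\varphi)}\;\langle\xi_\chi|\xi_\varphi\rangle=a_2(\sigma_\varphi)\langle\chi|\varphi\rangle^n+o(1).$$

Since $a_2$ is uniformly continuous and at least $p_0$, this proves (i) for $k_2$. Setting $s=0$ in (27) and integrating against $\hat f(t)$ proves (i) for $k_1$.

We now prove (ii). Let $x:=\sqrt n\operatorname{dist}(\chi,\varphi)$. For all $t$, we have $\|\psi_{\varphi,t}-U\varphi\|\le|t|\sqrt{V^*/n}$. If $(|s|+|t|)\sqrt{V^*}\le x/2$, the triangle inequality gives $\operatorname{dist}(\psi_{\chi,s},\psi_{\varphi,t})\ge x/(2\sqrt n)$, and so

$$|\langle\psi_{\chi,s}|\psi_{\varphi,t}\rangle|^n\le e^{-x^2/8}.$$

For the remaining $(s,t)$, bound this overlap by $1$. By (20) and (25),

$$p_0\,|\langle\xi_\chi|\xi_\varphi\rangle|\le\|\hat f\|_{L^1}^2\,e^{-x^2/8}+\iint_{(|s|+|t|)\sqrt{V^*}>x/2}|\hat f(s)\hat f(t)|\,ds\,dt.$$

The right-hand side does not depend on $n$, is bounded, and decays faster than every power of $x$. The same argument with $s=0$ bounds $\langle(U\chi)^{\otimes n}|\xi_\varphi\rangle$. Finally, $|\langle\chi|\varphi\rangle|^n\le e^{-x^2/2}$. This proves (ii). ∎

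### C. Superposing the Cutoffs

Let $\mathrm{Sym}_n$ be the symmetric subspace of $(RA)^{n}$. Its dimension is $D_n=\binom{n+d-1}{d-1}\le(2n)^{d-1}$. Let $\mu$ be $D_n$ times the uniform probability measure on $\mathbb S$. By [25, Chapter 7],

$$\int[\varphi]^{\otimes n}\,d\mu(\varphi)\ \text{ is the projector onto }\mathrm{Sym}_n.\tag{28}$$

For fixed $\chi$ and uniformly distributed $\varphi$, the probability that $\operatorname{dist}(\chi,\varphi)^2\le y$ is $y^{d-1}$ for $0\le y\le1$. Hence, for every $x>0$,

$$\mu\{\varphi:\sqrt n\operatorname{dist}(\chi,\varphi)\le x\}\le(2x^2)^{d-1}.\tag{29}$$

This bound does not depend on $n$, which is why no polynomial factor enters the error.

Fix $T>0$, and split $\mathbb S$ according to whether $\sqrt n\operatorname{dist}(\chi,\varphi)$ lies in $[0,T]$ or in $(2^iT,2^{i+1}T]$ for some $i\ge0$. Lemma 4 and (29) give

$$\limsup_{n\to\infty}\,\sup_\chi\int|k_j(\chi,\varphi)|\,d\mu(\varphi)\le c_0\sum_{i\ge0}\frac{(2\cdot4^{i+1}T^2)^{d-1}}{(2^iT)^{2d}}\le\frac{c_0\,8^{d}}{T^2}.$$

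Since $T$ is arbitrary, the left-hand side is zero. The same holds with the roles of $\chi$ and $\varphi$ exchanged. Let $\epsilon_n\to0$ be a common upper bound on these integrals for $j=1,2$.

For $u\in\mathrm{Sym}_n$, put $\hat u(\varphi):=\langle\varphi^{\otimes n}|u\rangle$. By (28), we have $u=\int\hat u(\varphi)\varphi^{\otimes n}d\mu$ and $\int|\hat u|^2d\mu=\|u\|^2$. Define a linear map $S$ on $\mathrm{Sym}_n$ by

$$Su:=\int\hat u(\varphi)\,\xi_\varphi\,d\mu(\varphi).\tag{30}$$

For a unit vector $u\in\mathrm{Sym}_n$, the definitions of $k_1$ and $k_2$ give

$$\|Su\|^2=1+\iint\overline{\hat u(\chi)}\,\hat u(\varphi)\,k_2(\chi,\varphi)\,d\mu(\chi)\,d\mu(\varphi),$$

$$\langle U^{\otimes n}u|Su\rangle=\int\alpha_\varphi|\hat u(\varphi)|^2d\mu(\varphi)+\iint\overline{\hat u(\chi)}\,\hat u(\varphi)\,k_1(\chi,\varphi)\,d\mu(\chi)\,d\mu(\varphi).$$

Since $2|\hat u(\chi)\hat u(\varphi)|\le|\hat u(\chi)|^2+|\hat u(\varphi)|^2$, each double integral is at most $\epsilon_n$ in modulus (Schur's test). Therefore

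$$\|Su\|^2\le1+\epsilon_n,\qquad\operatorname{Re}\langle U^{\otimes n}u|Su\rangle\ge\sqrt{p_0}-\epsilon_n.\tag{31}$$

### D. From Symmetric Inputs to All Inputs

We show that $S$ acts on $A^n$ alone. Let $W$ be a unitary on $R$. Then $\iota_{W\varphi}=W\iota_\varphi W^\dagger$, and so $\xi_{W\varphi}=W^{\otimes n}\xi_\varphi$. Invariance of $\mu$ gives $SW^{\otimes n}=W^{\otimes n}S$. By Schur–Weyl duality [25, Chapter 7], the operators $W^{\otimes n}$ span all permutation-invariant operators on $R^n$. Hence $SY=YS$ for every permutation-invariant $Y$ on $R^n$.

Let $\Gamma:=(\sum_i|i\rangle_R|i\rangle_A)^{\otimes n}\in\mathrm{Sym}_n$. Define $L:A^n\to B^nE^n$ as the unique operator with $(1_{R^n}\otimes L)\Gamma=S\Gamma$. Every $u\in\mathrm{Sym}_n$ equals $Y\Gamma$ for some permutation-invariant $Y$ on $R^n$. Consequently,

$$Su=YS\Gamma=(1_{R^n}\otimes L)u\qquad\text{for all }u\in\mathrm{Sym}_n.\tag{32}$$

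The vector $S\Gamma$ is permutation invariant, so $L$ intertwines the permutations of $A^n$ with those of $(BE)^n$. Thus $L^\dagger L$ and $\operatorname{Re}((U^{\otimes n})^\dagger L)$ are permutation-invariant Hermitian operators on $A^n$.

If $P$ projects onto an eigenspace of either operator, then $(1_{R^n}\otimes P)\Gamma$ is a nonzero eigenvector that lies in $\mathrm{Sym}_n$. So (31) and (32) bound every eigenvalue:

$$L^\dagger L\le(1+\epsilon_n)\,1_{A^n},\qquad\operatorname{Re}\big((U^{\otimes n})^\dagger L\big)\ge(\sqrt{p_0}-\epsilon_n)\,1_{A^n}.$$

Since $p_0>p$, the operator

$$\tilde U:=L/\sqrt{1+\epsilon_n}\tag{33}$$

is a conditional cutoff of $U^{\otimes n}$ at level $p$ for all large $n$.

### E. Bounding the Cutoff Information

It remains to verify (9). Fix $\varphi$ and put $\varsigma:=\varphi_R^{\otimes n}\otimes\varphi_B^{\otimes n}$. We work on the support of $\varsigma$, which contains that of $\varphi_{RB}^{\otimes n}$. Write $\varphi_{RB}^{\otimes n}=\sum_xxP_x$, where $x$ runs over the distinct positive eigenvalues. There are at most $\nu_n:=(n+1)^{|E|}$ of them.

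By Appendix B-A,

$$\sqrt{a_2(\sigma_\varphi)}\,\xi_\varphi=f_\varphi(\iota_\varphi^{(n)})(U\varphi)^{\otimes n}$$

for a function $f_\varphi:\mathbb R\to[0,1]$ that vanishes on $[\eta_n^*,\infty)$. Take a Schmidt decomposition of $(U\varphi)^{\otimes n}$ between $R^nB^n$ and $E^n$. On a term with coefficient $\sqrt x$, the operator $f_\varphi(\iota_\varphi^{(n)})$ acts as $Q_x:=f_\varphi(\log x-\log\varsigma)$ on $R^nB^n$. The operator $Q_x$ is a function of $\varsigma$ and satisfies $xQ_x^2\le e^{\eta_n^*}\varsigma$. Therefore

$$\operatorname{tr}_{E^n}[\xi_\varphi]=\frac1{a_2(\sigma_\varphi)}\sum_xx\,Q_xP_xQ_x\le\frac{\nu_n}{p_0}\,e^{\eta_n^*}\,\varphi_R^{\otimes n}\otimes\varphi_B^{\otimes n}.\tag{34}$$

Define the states

$$\omega_R:=D_n^{-1}\int\varphi_R^{\otimes n}\,d\mu(\varphi),\qquad\omega_B:=D_n^{-1}\int\varphi_B^{\otimes n}\,d\mu(\varphi).$$

The projector in (28) dominates each $[\varphi]^{\otimes n}$, so $\varphi_R^{\otimes n}\le D_n\omega_R$ for every $\varphi$. Taking $\varphi$ maximally entangled shows that $\omega_R$ is invertible.

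For a unit vector $u\in\mathrm{Sym}_n$, the Cauchy–Schwarz inequality applied to (30) gives $[Su]\le\int[\xi_\varphi]\,d\mu(\varphi)$. Together with (34), this yields

$$\operatorname{tr}_{E^n}[Su]\le\frac{\nu_nD_n^2}{p_0}\,e^{\eta_n^*}\,\omega_R\otimes\omega_B.$$

Take $u=\omega_R^{1/2}\Gamma$, which is a unit vector in $\mathrm{Sym}_n$. Using (32) and conjugating by $\omega_R^{-1/2}$, we obtain

$$\operatorname{tr}_{E^n}\big[(1_{R^n}\otimes L)\Gamma\big]\le\frac{\nu_nD_n^2}{p_0}\,e^{\eta_n^*}\,1_{R^n}\otimes\omega_B.$$

The left-hand side is the Choi operator of $\operatorname{tr}_{E^n}L(\cdot)L^\dagger$, and $1_{R^n}\otimes\omega_B$ is the Choi operator of $\mathcal R_{\omega_B}$. Hence the cutoff (33) satisfies (9) with $\omega=\omega_B$ and $\gamma=\eta_n^*+O(\log n)$. By (22),

$$\limsup_{n\to\infty}\frac{\mathfrak I_p(U^{\otimes n})-nC}{\sqrt n}\le r(p')+\delta.$$

Letting $\delta\downarrow0$ and $p'\downarrow p$ proves Lemma 2. ∎
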